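\documentclass[reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\setenumerate{label={\normalfont (\roman*)},itemsep=0pt}
\renewcommand{\subset}{\subseteq}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\half}[1]{\lfloor #1/2\rfloor}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{mainresult}{Theorem}
\newtheorem*{corollaryIntro}{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Well-balanced orientations of infinite graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the strong orientation theorem of Nash-Williams holds for graphs of every cardinality: each graph has an orientation that retains, from any vertex to any other, at least half of their edge-connectivity, rounded down.
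In particular, every $2k$-edge-connected graph has a $k$-arc-connected orientation.
The proof rests on a decomposition of locally finite graphs along finite $2$-edge-connected separators.
\end{abstract}

\maketitle

\section{Introduction}

\noindent By a classical theorem of Robbins~\cite{Robbins}, a finite graph has a strongly connected orientation if and only if it is $2$-edge-connected.
In 1960, Nash-Williams~\cite{NW} showed that much more is true:
\begin{equation}\tag{$\ast$}\label{finiteNW}
\text{\emph{Every finite graph has a well-balanced orientation.}}
\end{equation}
To explain this, write $\lambda_G(x,y)$ for the largest cardinality of a set of edge-disjoint $x$--$y$ paths in a graph~$G$, and $\lambda_D(x,y)$ for the corresponding number of directed paths from $x$ to~$y$ in an orientation $D$ of~$G$.
Then $D$ is \emph{well-balanced} if
\[
\lambda_D(x,y)\ge\half{\lambda_G(x,y)}
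\]
for all ordered pairs of distinct vertices $x,y$.
For infinite cardinals $\kappa$ we put $\half{\kappa}:=\kappa$.
Assertion~\eqref{finiteNW} is known as the \emph{strong} orientation theorem.
It implies the \emph{weak} one: every finite $2k$-edge-connected graph has an orientation $D$ that is \emph{$k$-arc-connected}, in that $\lambda_D(x,y)\ge k$ for all $x\neq y$.

Nash-Williams announced that his theorem extends to infinite graphs, but no proof appeared, and both forms of the extension became conjectures.
The strongest results towards them that we know of are as follows.
Egyed~\cite{Egyed} had already proved the weak form for $k=1$.
For general~$k$, Thomassen~\cite{Thomassen} showed that edge-connectivity $8k$ suffices, and this was lowered to $4k$ in work of Assem~\cite{Assem} and of Assem, Koloschin and Pitz~\cite{AKP}.
The optimal bound $2k$ was obtained in~\cite{AKP} for locally finite graphs with countably many ends, and by Aurichi, Magalh\~aes J\'unior and Pinto~\cite{AMP} for graphs with countably many edge-ends.
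The strong form was proved for rayless graphs by Pitz and Stegemann~\cite{PS}, and reduced to locally finite graphs in~\cite{AMP}.

In this paper we prove both conjectures for all graphs.
Our orientations also halve all the degrees and all the infinite bonds, where a \emph{bond} is a minimal non-empty cut:

\begin{mainresult}\label{Main}
Every graph $G$ has an orientation $D$ with the following properties:
\begin{enumerate}
\item $D$ is well-balanced;
\item every vertex $v$ has in-degree and out-degree at least $\half{d(v)}$;
\item every infinite bond $B$ of $G$ has $|B|$ edges in each of its two directions.
\end{enumerate}
\end{mainresult}

\begin{corollaryIntro}
Let $k\in\N$.
A graph, finite or infinite, has a $k$-arc-connected orientation if and only if it is $2k$-edge-connected.
\end{corollaryIntro}

The difficulty of the problem lies in the infinite cuts.
For a locally finite graph, compactness turns~\eqref{finiteNW} into an orientation in which every \emph{finite} cut has enough edges in both directions.
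This yields the required paths if they are allowed to run through ends, cf.~\cite{AMP}.
But the edges of an infinite bond may all point the same way, and then no finite directed path crosses it in the other direction; see Example~\ref{Ladder}.
Since there can be continuum many infinite bonds, we cannot attend to them one at a time.

We deal with all of them at once, by a construction resembling one in the duality theorems for stars and combs of B\"urger and Kurkofka~\cite{BK}.
They show that if a connected graph contains no subdivided infinite star with all its leaves in a given vertex set~$U$, then it has a locally finite tree-decomposition, with only finitely many vertices of $U$ in each part, whose adhesion sets are finite, pairwise disjoint and \emph{connected} \cite[Theorem~7]{BK}.
Their separators are found recursively, each strictly beyond the previous one, and each is enlarged until it is connected.
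A connected separator offers a shortcut to every path that crosses it and returns.
To offer the same to directed paths a separator should be strongly connected, so before we orient it, it should be $2$-edge-connected.
This can be arranged if we allow separators to fall apart along bridges, and if we count a single vertex as a $2$-edge-connected graph.
Let us say that a cut \emph{splits} a vertex set if that set meets both its sides.

\begin{mainresult}\label{Partition}
The vertex set of every connected locally finite graph has a partition into finite classes, each inducing a $2$-edge-connected subgraph, such that every infinite bond splits infinitely many of the classes.
\end{mainresult}

\noindent Theorem~\ref{Partition} makes no assumption on the edge-connectivity or on the ends of the graph.
To see how it helps, note that any orientation in which all the classes are strongly connected has infinitely many edges in both directions of every infinite bond.
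And making disjoint finite subgraphs strongly connected is a requirement that the finite theory can meet along with~\eqref{finiteNW}, and that survives compactness.

Section~\ref{sec:tools} collects the facts about cuts and about finite graphs that we need.
We prove Theorem~\ref{Partition} in Section~\ref{sec:separators}, and Theorem~\ref{Main} in Section~\ref{sec:orientations}.
Apart from textbook material, the proofs use two published results: the odd-vertex pairing theorem of Nash-Williams (Theorem~\ref{Pairing}) and a decomposition theorem of Laviolette (Theorem~\ref{Laviolette}).

\section{Tools and terminology}\label{sec:tools}

\noindent Our terminology is that of~\cite{Diestel}, except that graphs may have parallel edges.
Two parallel edges form a cycle.
Loops are irrelevant to our results, and we exclude them.
A graph is \emph{countable} if it has countably many vertices and edges, and \emph{locally finite} if every vertex is incident with only finitely many edges.
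We call a graph \emph{$2$-edge-connected} if it is connected and has no bridge; this includes~$K^1$.

\subsection{Cuts and bonds}

Let $G$ be a graph and $X\subset V(G)$.
The \emph{cut} $E_G(X)$ is the set of edges with exactly one endvertex in~$X$, and $d_G(X)$ is its cardinality.
If $D$ is an orientation of~$G$, then $d_D^+(X)$ is the number of edges of this cut that are directed away from~$X$.

Suppose that $G$ is connected.
Then the cut $E_G(X)$ determines the bipartition $\{X,V(G)\setminus X\}$, and we say that it \emph{separates} the vertices in $X$ from those outside~$X$.
We call $S\subset V(G)$ a \emph{shore} if $G[S]$ and $G-S$ are both non-empty and connected.
The bonds of $G$ are precisely the cuts $E_G(S)$ with $S$ a shore.

We use Menger's theorem in the form
\[
\lambda_G(x,y)=\min_X d_G(X)\qquad\text{and}\qquad\lambda_D(x,y)=\min_X d^+_D(X),
\]
where $X$ ranges over the vertex sets that contain $x$ but not~$y$.
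This holds in infinite graphs too.
If the minimum is finite, the proof by augmenting paths applies.
If it is infinite, consider any inclusion-maximal set of edge-disjoint (directed) $x$--$y$ paths: their edges meet all such paths, so there are enough of them.

\begin{lemma}\label{CutToBond}
Let $G$ be a connected graph and $X\subset V(G)$.
\begin{enumerate}
\item For all $x\in X$ and $y\notin X$ there is a shore $S$ with $x\in S$ and $y\notin S$ such that every edge of $E_G(S)$ joins a vertex in $S\cap X$ to a vertex outside $S\cup X$.
\item The cut $E_G(X)$ is a disjoint union of bonds $E_G(S)$ as in~\emph{(i)}.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $T$ be the vertex set of the component of $G-X$ that contains~$y$, and let $S$ be the vertex set of the component of $G-T$ that contains~$x$.
Every component of $G-T$ has a neighbour in~$T$, so $G-S$ is connected and $S$ is a shore.
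Every edge leaving $S$ ends in~$T$.
Its endvertex in $S$ is then a neighbour of a component of $G-X$, and so it lies in~$X$.

(ii) Apply this construction to the endvertices of each edge of $E_G(X)$.
The resulting bond contains that edge, and each of its edges gives rise to the same sets $T$ and~$S$.
Hence the bonds obtained cover $E_G(X)$, and any two of them are equal or disjoint.
\end{proof}

\subsection{Fair orientations}

It will be convenient to express (i) and (iii) of Theorem~\ref{Main} together, as a condition on bonds.

\begin{definition}
An orientation $D$ of a connected graph $G$ is \emph{fair} if every shore $S$ of $G$ satisfies the following:
\begin{enumerate}[label={\normalfont (F\arabic*)}]
\item if $d_G(S)$ is finite, then $d_D^+(S)\ge\half{\lambda_G(x,y)}$ for all $x\in S$ and $y\notin S$;
\item if $d_G(S)$ is infinite, then $d_D^+(S)=d_G(S)$.
\end{enumerate}
An orientation is \emph{smooth at} a vertex $v$ if both the in-degree and the out-degree of $v$ are at least $\half{d(v)}$.
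It is \emph{smooth} if it is smooth at every vertex.
\end{definition}

\noindent The complement of a shore is a shore, so (F1) and (F2) concern both directions of every bond.
In particular, reversing all the edges of a fair orientation leaves it fair.

\begin{lemma}\label{FairIsBalanced}
Every fair orientation $D$ of a connected graph $G$ is well-balanced.
\end{lemma}

\begin{proof}
Given $x\neq y$, choose a set $X$ with $x\in X$, $y\notin X$ and $d^+_D(X)=\lambda_D(x,y)$.
Let $S$ be the shore provided by Lemma~\ref{CutToBond}~(i), so that $d_D^+(S)\le d_D^+(X)$.
If $d_G(S)$ is finite, we are done by~(F1).
Otherwise (F2) gives $d_D^+(S)=d_G(S)\ge\lambda_G(x,y)$.
\end{proof}

\subsection{Finite graphs}

Nash-Williams derived~\eqref{finiteNW} from his odd-vertex pairing theorem; see Frank~\cite{Frank} for a shorter proof.

\begin{theorem}[{\cite{NW}}]\label{Pairing}
For every finite graph $G$ there is a set $M$ of new edges, forming a perfect matching on the vertices of odd degree in~$G$, such that
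\[
d_M(X)\le d_G(X)-2\half{\lambda_G(x,y)}
\]
whenever $X\subset V(G)$, $x\in X$ and $y\notin X$.
Here $d_M(X)$ counts the edges of $M$ with exactly one endvertex in~$X$.
\end{theorem}

We need a known strengthening of~\eqref{finiteNW}, which also follows from the results of Kir\'aly and Szigeti~\cite{KS} on simultaneous orientations.
The device of prescribing trails in the Eulerian graph $G+M$ was used for infinite graphs in~\cite{AKP}.

\begin{lemma}\label{FiniteLemma}
Let $W_1,\ldots,W_r$ be edge-disjoint $2$-edge-connected subgraphs of a finite graph~$G$.
Then $G$ has a smooth well-balanced orientation in which every $W_i$ is strongly connected.
\end{lemma}

\begin{proof}
Each $W_i$ can be built from a single vertex by successively adding \emph{ears}: paths with precisely their two endvertices and none of their edges in the graph built so far, or cycles with precisely one vertex in that graph~\cite{Robbins}.
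Fix such a construction for every~$i$.
If each ear is oriented as a directed path or cycle, in either of its two directions, then $W_i$ is strongly connected, by induction on the number of ears.

Let $M$ be as in Theorem~\ref{Pairing}.
All the degrees in $G+M$ are even.
They remain even if we replace the edges of each ear by one new edge between its endvertices, or by a loop at one of its vertices if the ear is a cycle.
Orient the resulting graph so that in-degree equals out-degree at every vertex, and then direct each ear like the edge that replaced it.
We obtain an orientation of $G+M$ in which all the ears are directed and in-degree still equals out-degree at every vertex.
Let $D$ be its restriction to~$G$.

Every $W_i$ is strongly connected in~$D$.
As no vertex is incident with more than one edge of~$M$, the orientation $D$ is smooth.
Finally, let $x\in X\subset V(G)$ and $y\notin X$.
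Exactly half of the edges of $E_{G+M}(X)$ are directed away from~$X$, so
\[
d_D^+(X)\ge\frac{d_G(X)+d_M(X)}{2}-d_M(X)\ge\half{\lambda_G(x,y)}.
\]
By Menger's theorem, $D$ is well-balanced.
\end{proof}

\section{Separators}\label{sec:separators}

\noindent Our aim in this section is Theorem~\ref{Partition}.
We shall find the classes layer by layer, in such a way that each layer on its own catches every infinite bond that reaches down to it:

\begin{proposition}\label{Layers}
Let $G$ be a connected locally finite graph.
There are finite sets $\emptyset=A_0\subset A_1\subset\cdots$ with union $V(G)$ and partitions $\cW_n$ of the sets $A_{n+1}\setminus A_n$ such that, for all $n\in\N$:
\begin{enumerate}
\item every class of $\cW_n$ induces a $2$-edge-connected subgraph of~$G$;
\item every component of $G-A_{n+1}$ has all its neighbours in one class of~$\cW_n$.
\end{enumerate}
\end{proposition}

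\noindent The recursion resembles the construction of disjoint connected separators in~\cite[Section~4.2]{BK}.
The step in which a separator is made connected corresponds to the following lemma.

\begin{lemma}\label{OneStep}
Let $N$ be a finite non-empty set of vertices in a connected locally finite graph~$K$.
Then there are a finite set $Z$ with $N\subset Z\subset V(K)$ and a partition of~$Z$ into classes inducing $2$-edge-connected subgraphs of~$K$, such that every component of $K-Z$ has all its neighbours in one class.
\end{lemma}

\begin{proof}
Pick a finite tree $T\subset K$ that contains~$N$.
For every edge of $T$ that lies on a cycle of~$K$, choose one such cycle.
Let $Z$ consist of the vertices of $T$ and of the chosen cycles, and put $H:=K[Z]$.

The graph $H$ is finite and connected, and we claim that all its bridges are bridges of~$K$.
Indeed, the union of $T$ and the chosen cycles is a connected spanning subgraph of~$H$, so it contains every bridge of~$H$.
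A bridge of $H$ lies on none of the chosen cycles.
So it is an edge of $T$ for which no cycle was chosen, and thus it is a bridge of~$K$.

As our classes we take the vertex sets of the components that remain of $H$ when all its bridges are deleted.
These components are $2$-edge-connected induced subgraphs of~$K$.
Suppose that a component $C$ of $K-Z$ has neighbours $u$ and $v$ in distinct classes.
Any $u$--$v$ path in $H$ contains a bridge of~$H$.
Together with a $u$--$v$ path through~$C$ it forms a cycle of $K$ containing that bridge, contrary to our claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Layers}]
Fix a vertex $r$ of~$G$, and suppose that the finite set $A_n$ has been defined.
Since $G$ is connected and locally finite, $G-A_n$ has only finitely many components.
For each such component $K$ let $N_K$ be the set of its vertices that have a neighbour in~$A_n$; for $n=0$ put $N_K:=\{r\}$ instead.
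This set is finite and non-empty, so Lemma~\ref{OneStep} provides a finite set $Z_K$ with $N_K\subset Z_K\subset V(K)$, and a partition of~$Z_K$.
Let $A_{n+1}$ be the union of $A_n$ and all the sets~$Z_K$, and let $\cW_n$ consist of all their classes.

Then (i) holds.
Every component $C$ of $G-A_{n+1}$ is a component of some $K-Z_K$.
As $C$ avoids~$N_K$, it has no neighbour in~$A_n$.
So its neighbours in $G$ are its neighbours in~$K$, and these lie in one class.
This proves~(ii).
Finally, $A_{n+1}$ contains all the vertices at distance at most $n$ from~$r$, so the sets $A_n$ exhaust~$V(G)$.
\end{proof}

To compare this with the result of B\"urger and Kurkofka, take as parts the sets $Z_K$, each together with the class of the previous layer that contains the neighbours of~$K$.
These form a locally finite tree-decomposition of $G$ into finite parts whose adhesion sets are classes.
In particular, its adhesion sets are $2$-edge-connected, and any two of them are equal or disjoint.

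\begin{proof}[Proof of Theorem~\ref{Partition}]
Let $G$ be connected and locally finite.
We show that the partition $\bigcup_n\cW_n$ from Proposition~\ref{Layers} is as desired.
Let $B=E_G(S)$ be an infinite bond.
For all large enough~$n$ the set $A_{n+1}$ meets both $S$ and its complement, and it suffices to show for each such $n$ that $B$ splits a class of~$\cW_n$.

Suppose not, and consider any component $C$ of $G-A_{n+1}$.
Its neighbours lie in one class of~$\cW_n$, and hence on one side of~$B$; by symmetry we may assume that they lie in~$S$.
The graph $G-S$ is connected, avoids the neighbourhood of~$C$, and has a vertex in~$A_{n+1}$.
Therefore it avoids~$C$.
Thus $C$ and its neighbours all lie in~$S$, and no edge of $B$ has an endvertex in~$C$.
As $C$ was arbitrary, $B$ is contained in the finite graph $G[A_{n+1}]$, a contradiction.
\end{proof}

\section{Orientations}\label{sec:orientations}

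\noindent By Lemma~\ref{FairIsBalanced}, applied to each component, Theorem~\ref{Main} will follow once we have shown

\begin{theorem}\label{FairTheorem}
Every connected graph has a smooth fair orientation.
\end{theorem}

We prove this first for locally finite graphs, which is where Theorem~\ref{Partition} is used, then essentially for countable graphs, and then in general.
The last two steps follow a known route: reductions of this kind were carried out by Thomassen~\cite{Thomassen} for the weak form of the problem, and in~\cite{PS,AMP} for the strong form.
We give full proofs, because we have to keep track of degrees and infinite bonds as well.

\subsection{Locally finite graphs}

Let us first see that (F1) alone would not be enough.

\begin{example}\label{Ladder}
Orient the one-way infinite ladder, with vertices $a_n$ and $b_n$ for $n\in\N$, by directing its edges from $a_n$ to $a_{n+1}$, from $b_{n+1}$ to~$b_n$, and from $b_n$ to~$a_n$.
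Every vertex starts a directed ray and can be reached from all but finitely many of the~$b_n$.
As one side of every finite cut is finite, every non-empty finite cut has an edge in each direction.
All the degrees are at most~$3$, so (F1) holds.
But no edge leaves the shore $\{\,a_n\mid n\in\N\,\}$, and there is no directed path from $a_0$ to~$b_0$.
\end{example}

\begin{proposition}\label{LocallyFinite}
Every connected locally finite graph $G$ has a smooth fair orientation.
\end{proposition}

\begin{proof}
Let $\cW$ be a partition of $V(G)$ as in Theorem~\ref{Partition}, and let $A_1\subset A_2\subset\cdots$ be non-empty finite unions of classes that exhaust~$V(G)$.
Obtain $G_n$ from $G$ by contracting every component of $G-A_n$ to a vertex, deleting loops but keeping parallel edges.
Then $G_n$ is finite, and its edges are the edges of $G$ with an endvertex in~$A_n$.
By Lemma~\ref{FiniteLemma}, it has a smooth well-balanced orientation $D_n$ in which $G[W]$ is strongly connected for every class $W\subset A_n$.

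Since $G$ has only countably many edges, a diagonal argument yields an orientation $D$ of $G$ that agrees, on any given finite set of edges, with $D_n$ for infinitely many~$n$.
Applying this to the edges at a vertex shows that $D$ is smooth.
Applying it to the edges inside a class shows that $G[W]$ is strongly connected in $D$ for every $W\in\cW$.

To verify that $D$ is fair, let $S$ be a shore of $G$ and $B:=E_G(S)$.
If $B$ is infinite, then it splits infinitely many classes.
Each of these, being strongly connected, spans an edge directed from $S$ to its complement.
The classes are disjoint, so $d_D^+(S)=\aleph_0=|B|$.
This proves~(F2).

Now suppose that $B$ is finite, and let $x\in S$ and $y\notin S$.
Choose $n$ so that $A_n$ contains $x$, $y$ and the endvertices of all the edges in~$B$, and so that $D$ agrees with $D_n$ on~$B$.
No component of $G-A_n$ contains an edge of~$B$, so each lies inside or outside~$S$.
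Hence $B$ is a cut of $G_n$ that separates $x$ from~$y$, and therefore $d_D^+(S)\ge\lambda_{D_n}(x,y)$.
Every cut of $G_n$ that separates $x$ from $y$ is also such a cut of~$G$, so $\lambda_{G_n}(x,y)\ge\lambda_G(x,y)$.
As $D_n$ is well-balanced, we obtain
\[
d_D^+(S)\ge\lambda_{D_n}(x,y)\ge\half{\lambda_{G_n}(x,y)}\ge\half{\lambda_G(x,y)},
\]
which is~(F1).
\end{proof}

\subsection{Countable graphs}

We handle vertices of infinite degree by expanding them into rays of growing multiplicity.

\begin{proposition}\label{Countable}
Every connected countable graph $G$ has a fair orientation that is smooth at all the vertices of finite degree.
\end{proposition}

\begin{proof}
For every vertex $v$ of infinite degree enumerate its incident edges as $e_0^v,e_1^v,\ldots$.
Replace $v$ with new vertices $v_0,v_1,\ldots$, let $e_i^v$ end in $v_i$ instead of~$v$, and join $v_j$ to $v_{j+1}$ by $j+1$ new parallel edges, labelled $0,\ldots,j$.
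Put $V_v:=\{\,v_i\mid i\in\N\,\}$.
The vertices $v$ of finite degree are kept, and for these we put $V_v:=\{v\}$.
The resulting graph $G^*$ is connected and locally finite.
By Proposition~\ref{LocallyFinite} it has a smooth fair orientation~$D^*$.
Let $D$ be the orientation that $D^*$ induces on $E(G)\subset E(G^*)$.
Clearly, $D$ is smooth at the vertices of finite degree.

Let $S$ be a shore of~$G$.
Since every $V_v$ is connected in~$G^*$, the set $S^*:=\bigcup_{v\in S}V_v$ is a shore of~$G^*$.
It defines the same bond as~$S$, and $d_D^+(S)=d_{D^*}^+(S^*)$.
Thus $D$ inherits (F2) from~$D^*$.

For (F1), suppose that $d_G(S)$ is finite, and let $x\in S$ and $y\notin S$.
Then $\ell:=\lambda_G(x,y)$ is finite, and it suffices to find $x^*\in V_x$ and $y^*\in V_y$ with $\lambda_{G^*}(x^*,y^*)\ge\ell$.
Fix $\ell$ edge-disjoint $x$--$y$ paths in~$G$, and choose $n$ so that $i\le n$ whenever they use an edge~$e_i^v$.
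Put $v^*:=v_n$ if $v$ has infinite degree, and $v^*:=v$ otherwise.
For $i\le n$ let $Q_i^v$ be the path $v_i\ldots v_n$ that uses only edges labelled~$i$.
These paths are edge-disjoint.
Extending every used edge $e_i^v$ by $Q_i^v$, we turn the edges $uv$ of our $\ell$ paths into edge-disjoint $u^*$--$v^*$ paths of~$G^*$.
These combine to $\ell$ edge-disjoint $x^*$--$y^*$ walks, as required.
\end{proof}

\subsection{Arbitrary graphs}

A \emph{decomposition} of a connected graph $G$ is a set $\cH$ of connected subgraphs whose edge sets partition~$E(G)$.
Call $\cH$ \emph{faithful} if every finite bond of every member of $\cH$ is a bond of~$G$.
Laviolette's theorem on bond-faithful decompositions includes the following statement; see also~\cite{Soukup}.

\begin{theorem}[{\cite{Laviolette}}]\label{Laviolette}
Every connected graph without parallel edges has a faithful decomposition into countable graphs.
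\end{theorem}

\begin{lemma}\label{Gluing}
Let $\cH$ be a faithful decomposition of a connected graph~$G$.
\begin{enumerate}
\item Every finite bond of $G$ is a bond of some member of~$\cH$.
\item If an orientation $D$ of $G$ is fair on every member of~$\cH$, then $D$ is fair.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S$ be a shore of $G$ and $B:=E_G(S)$.
For every $H\in\cH$, the set $B\cap E(H)$ is the cut $E_H(S\cap V(H))$.
Write each of these cuts as a disjoint union of bonds of~$H$, as in Lemma~\ref{CutToBond}~(ii).
This partitions $B$ into bonds $B'$ of members of~$\cH$, and the endvertices in $S$ of the edges of any one $B'$ all lie on the same side of~$B'$.
If some $B'$ is finite, then it is a bond of~$G$, and so $B'=B$ by the minimality of~$B$.
This proves~(i).

For (ii), suppose first that $B$ is infinite.
Then all the bonds $B'$ are infinite.
By (F2) for the members of~$\cH$, each $B'$ has $|B'|$ edges directed away from~$S$.
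Summing over all~$B'$ gives $d_D^+(S)=|B|$.

Now suppose that $B$ is finite, and let $x\in S$ and $y\notin S$.
By~(i), $B$ is a bond of some $H\in\cH$, with shore $S\cap V(H)$.
Pick an $x$--$y$ path $P$ in~$G$.
It contains an edge of~$B$, so it has a first vertex $x'$ and a last vertex $y'$ in~$H$.
The segments $xPx'$ and $y'Py$ contain no edge of~$H$.
In particular they avoid~$B$, so $x'\in S$ and $y'\notin S$.
By (F1) for~$H$ we have $d_D^+(S)\ge\half{\lambda_H(x',y')}$, and it remains to show that $\lambda_H(x',y')\ge\lambda_G(x,y)$.

By Menger's theorem and Lemma~\ref{CutToBond}~(i), some bond $F$ of $H$ with $|F|=\lambda_H(x',y')$ separates $x'$ from~$y'$.
Since $|F|\le|B|$ is finite, $F$ is a bond of~$G$.
Any $x'$--$y'$ path in $H$ has an odd number of edges in~$F$, while $xPx'$ and $y'Py$ have none.
So some $x$--$y$ walk in $G$ traverses $F$ an odd number of times, which means that $F$ separates $x$ from~$y$ in~$G$.
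Hence $\lambda_G(x,y)\le|F|=\lambda_H(x',y')$.
\end{proof}

With this we can complete the proof of Theorem~\ref{FairTheorem}, and thereby that of Theorem~\ref{Main}.

\begin{proof}[Proof of Theorem~\ref{FairTheorem}]
Let $G$ be a connected graph with at least one edge.
We may assume that $G$ has no parallel edges.
Indeed, subdivide every edge once.
A smooth orientation of the subdivision directs the two halves of every edge consistently, and so it induces a smooth orientation of~$G$.
A shore $S$ of $G$ extends to a shore of the subdivision by adding the subdividing vertices of the edges that meet~$S$, and the values $\lambda_G(x,y)$ are unchanged.
So fairness passes to $G$ as well.

First we find a smooth fair orientation for every block $H$ of~$G$.
By Theorem~\ref{Laviolette}, $H$ has a faithful decomposition into countable graphs.
Orient each of them as in Proposition~\ref{Countable}.
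The resulting orientation of $H$ is fair by Lemma~\ref{Gluing}~(ii).
To see that it is smooth, let $v$ be a vertex of~$H$.
Since $H-v$ is connected, the edges of $H$ at $v$ form a bond.
If this bond is infinite, then (F2) implies smoothness at~$v$.
If it is finite, then by Lemma~\ref{Gluing}~(i) it lies in a single member of the decomposition, whose orientation is smooth at~$v$.

The blocks form a faithful decomposition of~$G$.
For if $H$ is a block, then every component of $G-H$ has exactly one neighbour in~$H$, and adding each component to the side of its neighbour shows that every bond of $H$ is a bond of~$G$.
So by Lemma~\ref{Gluing}~(ii) the orientations of the blocks combine to a fair orientation of~$G$, and they still do so if we reverse any of them.
We use this freedom to achieve smoothness.

Fix a vertex $r$, and for every block $H$ let $v_H$ be its unique vertex closest to~$r$.
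Every vertex $v$ lies in at most one block $H$ with $v_H\neq v$, and for this block $v_H$ is closer to $r$ than $v$ is.
We treat the vertices $v$ in order of increasing distance from~$r$, deciding at $v$ which of the blocks $H$ with $v_H=v$ to reverse.
In a block where the degree of $v$ is even or infinite, its in-degree equals its out-degree.
In each of the other blocks containing~$v$, the two differ by one.
Group these other blocks into pairs, leaving out at most one.
Every pair contains a block $H$ with $v_H=v$.
Reverse this block if necessary, so that in the union of the pair the in-degree and the out-degree of $v$ agree.
Now the orientation is smooth at~$v$, and no block containing $v$ is changed at a later step.
The orientation obtained in the end is therefore smooth and fair.
\end{proof}

The bonds in Theorem~\ref{Main}~(iii) cannot be replaced with arbitrary cuts:

\begin{example}
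In any orientation of an infinite star, infinitely many edges point towards the centre or infinitely many point away from it.
These edges form an infinite cut with no edge in one of its two directions.
\end{example}

For finite graphs, Nash-Williams~\cite{NW} also showed that a well-balanced orientation can be chosen so as to induce a well-balanced orientation on any one prescribed subgraph; see~\cite{KS} for a proof.
Our argument does not give this for infinite graphs, because the classes of Theorem~\ref{Partition} may contain edges both inside and outside that subgraph.

\begin{problem}
Given an infinite graph $G$ and a subgraph $H\subset G$, is there always a well-balanced orientation of $G$ that induces a well-balanced orientation of~$H$?
\end{problem}

\end{document}
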